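# The $C^0$ flux conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension at least 34 we construct a closed symplectic manifold whose Hamiltonian group is not $C^0$-closed in the identity component of its symplectomorphism group. The non-Hamiltonian limit is even the time-one map of a continuous Hamiltonian flow. We also show that the identity component need not be $C^0$-closed in the symplectomorphism group, and that symplectically homeomorphic closed manifolds need not be diffeomorphic. The examples come from exotic families of compactly supported symplectomorphisms of standard $\mathbb R^{2n}$. In particular, $\mathrm{Symp}_c(\mathbb R^{2n})$ is not contractible for $n\ge 12$.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic manifold. Following Oh and Müller [OM, Oh], a path of homeomorphisms $(\lambda_t)_{0\le t\le1}$ is a *continuous Hamiltonian flow* if it is the uniform limit of the flows of a uniformly convergent sequence of smooth Hamiltonians. The time-one maps form a group $\mathrm{Hameo}(M)$, contained in the $C^0$-closure of $\mathrm{Ham}(M)$.

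Such a flow determines its normalized Hamiltonian, and there is a local version of this uniqueness theorem [Vi, Oh, BS]. A basic remaining issue is whether $C^0$ limits create new *smooth* Hamiltonian maps. It has three standard formulations.

1. **The $C^0$ flux conjecture** (Banyaga [Ba]; see [LMP]). The group $\mathrm{Ham}(M)$ is $C^0$-closed in the identity component $\mathrm{Symp}_0(M)$.
2. **Its weak form** (Seyfaddini; see [Bu, §1.2]). Is $\mathrm{Hameo}(M)\cap \mathrm{Symp}_0(M)=\mathrm{Ham}(M)$?
3. Is $\mathrm{Symp}_0(M)$ $C^0$-closed in $\mathrm{Symp}(M)$? (See [LMP] and [AMW, Question 1.1].)

### Previous results

Ono [On] proved the $C^1$ version of the flux conjecture. Let $\Gamma$ be the flux group, and let $\Gamma_{\rm top}$ be its analogue for loops of arbitrary self-maps. Lalonde, McDuff and Polterovich [LMP] proved the $C^0$ conjecture for Lefschetz manifolds with $\Gamma=\Gamma_{\rm top}$. Buhovsky [Bu] removed the Lefschetz hypothesis. He also proved that a smooth symplectic isotopy which is a $C^0$ limit of Hamiltonian isotopies is Hamiltonian. Atallah, Mak and Wu [AMW] answered the third question positively for most positive rational surfaces. To my knowledge all three problems were open in general.

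The group $\mathrm{Symp}_c(\mathbb R^{2n})$ is contractible for $n\le2$, the case $n=2$ being Gromov's theorem [Gr]. Its contractibility for $n>2$ is listed as unknown in [GN]. Exotic diffeomorphisms have been used to produce nontrivial families of symplectomorphisms of $T^*S^n$ by Dimitroglou Rizell and Evans [DE]. Casals, Keating and Smith [CKS] realized an exotic diffeomorphism on a disc with a *non-standard* symplectic form.

### New results

Let $N\to T^2$ be the principal circle bundle of Euler number 7, with a connection form $\vartheta$ satisfying $d\vartheta=7\,dx\wedge dy$. The form $dx\wedge\vartheta+dy\wedge du$ is symplectic on $N\times S^1$. Its products with standard tori are symplectic nilmanifolds
$$X_n=N\times T^{2n-3},\qquad \dim X_n=2n .$$
A homeomorphism is called *symplectic* if it is locally a uniform limit of symplectic embeddings.

**Theorem A.** *For every $n\ge17$ there is a closed symplectic manifold $M^{2n}$ with the following properties.*

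1. *There is a smooth symplectic flow $T_t$ on $M$ with $T_1\in\mathrm{Hameo}(M)$ and $T_1\notin\mathrm{Ham}(M)$. Thus the $C^0$ flux conjecture and its weak form both fail.*
2. *The manifold $M$ is symplectically homeomorphic to $X_n$, but is not diffeomorphic to it.*

**Theorem B.** *For every $n\ge16$ there is a continuous Hamiltonian flow $\lambda_t$ on $X_n$ such that each $\lambda_t$ is a smooth symplectomorphism, and no $\lambda_t$ with $t>0$ is smoothly isotopic to the identity. In particular, $\mathrm{Symp}_0(X_n)$ is not $C^0$-closed in $\mathrm{Symp}(X_n)$.*

**Theorem C.** *Let $n\ge12$ and $q\ge1$, with $q+2n\equiv4\pmod{12}$. There is a map*
$$\Sigma^qN_+\longrightarrow \mathrm{Symp}_c(\mathbb R^{2n},\omega_{\rm std})$$
*which is not null-homotopic even in $\mathrm{Diff}_c(\mathbb R^{2n})$. Consequently $\mathrm{Symp}_c(\mathbb R^{2n})$ has infinitely many nonzero homotopy groups.*

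I have not tried to minimize the dimensions. The argument does not decide whether $\mathrm{Symp}_c(\mathbb R^{2n})$ is connected.

### The idea

A compactly supported diffeomorphism of $\mathbb R^{12}$ lifts to a contactomorphism of the cosphere bundle $\mathbb R^{12}\times S^{11}$. The lift is supported near a Legendrian sphere, so it can be transplanted along any Legendrian sphere in standard $\mathbb R^{23}$. Transplanting multiplies a smoothing invariant of the lift by the framed bordism class of that sphere. By the $h$-principle, this class can be chosen nonzero at the prime 7.

We make the product nonzero by using a family parametrized by a mod 7 Moore space. The family comes from Milnor's vector bundle which is topologically trivial but not trivial [Mi]. We convert it into a family of symplectomorphisms of $\mathbb R^{24}$, and then into a single symplectomorphism of $X_n$. Rescaling contracts this map along a continuous Hamiltonian flow. Its symplectic mapping torus is the counterexample.

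Several ingredients have precedents. Cotangent lifts of exotic diffeomorphisms are used in [DE]. The passage from contact loops to symplectomorphisms, and its relation to the Gromoll map, appear in [CKS]. Secondary compositions are combined with Morlet's theorem in [CSS]. Our product is a variant of the Milnor–Munkres–Novikov pairing. The use of symplectic mapping tori to study flux is due to Seidel (see [Bu, §1.1]). Detecting exotic structures by topological rigidity follows Farrell and Jones [FJ].

## 2. Smoothing invariants

We write $X^+$ for the one-point compactification of $X$, and $X_+$ for $X$ with a disjoint base point. Put
$$P^m=S^{m-1}\cup_7e^m .$$
Then $\widetilde{KO}(P^{4j})\cong\mathbb Z/7$.

Let $\mathrm{Top}(n)$ be the group of homeomorphisms of $\mathbb R^n$ fixing $0$. The stable fibration $\mathrm{Top}/O\to BO\to B\mathrm{Top}$ is a fibration of infinite loop spaces. Hence
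$$E(Z)=[Z,\mathrm{Top}/O]$$
is the degree zero part of a reduced cohomology theory. There is a natural homomorphism $\nu:E(Z)\to\widetilde{KO}(Z)$, whose image consists of stably topologically trivial bundles.

### 2.1. Classical results

We use the following four theorems.

**(S) Smoothing theory** [KS, Essay IV]. Let $X$ be a smooth manifold without boundary, of dimension at least 5, and let $A\subset X$ be closed. A second smooth structure on $X$, equal to the first near $A$, has a classifying map $(X,A)\to(\mathrm{Top}/O,*)$. Its homotopy class depends only on the concordance class relative to $A$, and is trivial for the original structure. It is natural under open embeddings and under products with smooth manifolds. Its image under $\nu$ is the difference of the two tangent bundles, relative to their identification near $A$.

For a homeomorphism $h:X\to X'$ of smooth manifolds, let $\sigma(h)\in E(X_+)$ classify the structure pulled back by $h$.

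**(R) Rigidity of nilmanifolds** [Wa, §15B; FH]. Let $X$ be a closed nilmanifold of dimension at least 5. A self-homotopy equivalence of $X\times[0,1]$ which restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism.

It follows that homotopic homeomorphisms $h,h':X\to X'$ pull back concordant structures. Thus $\sigma(h)=\sigma(h')$.

**(M) Morlet's theorem** [BL, §4; KS, Essay V]. For $n\ge5$ there is a weak equivalence
$$\mathrm{Diff}_c(\mathbb R^n)\simeq\Omega^{n+1}\big(\mathrm{Top}(n)/O(n)\big).$$
It identifies the derivative map $\mathrm{Diff}_c(\mathbb R^n)\to\Omega^nGL_n(\mathbb R)$ with the $n$-fold looping of the connecting map $\Omega(\mathrm{Top}(n)/O(n))\to O(n)$. In particular, the derivative becomes null-homotopic in $\mathrm{Top}(n)$. Moreover, the map $\mathrm{Top}(n)/O(n)\to \mathrm{Top}/O$ is $(n+1)$-connected.

**(T) Sullivan's Thom class** [Su, Ch. 6; MM, Ch. 5]. An oriented topological $\mathbb R^{4r}$-bundle $\tau$ over a finite complex has a Thom class $\Delta$ in $K[\frac12]$-theory satisfying
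$$\mathrm{ch}\,\Delta=L(\tau)^{-1}U .$$
Here $U$ is the cohomological Thom class and $L$ is the total Hirzebruch class. This is the complexification of Sullivan's $KO[\frac12]$-orientation. The stable PL and topological theories agree away from 2.

### 2.2. The invariant of an isotopy

Let $X,Y$ be manifolds. An *admissible isotopy* of $X\times Y$ is a continuous path of homeomorphisms $(h_u)_{0\le u\le1}$ such that $h_0=\mathrm{id}$, the map $h_1$ is a diffeomorphism, and all $h_u$ are supported in $C\times Y$ for one compact set $C\subset X$. We allow $Y$ to be a point.

Make the path stationary near its ends and extend it constantly to $u\in\mathbb R$. Pull back the smooth structure of $X\times Y\times\mathbb R$ by $(w,u)\mapsto(h_u(w),u)$. The result is standard outside $C\times Y\times[0,1]$. So (S) gives a class
$$\kappa(h)\in E(S^1\wedge X^+\wedge Y_+).$$
It has the following properties.

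* **(K1)** It is unchanged by a homotopy of admissible isotopies with fixed ends and a common $C$. It is also unchanged by appending a smooth isotopy with the same type of support.
* **(K2)** Restriction to an invariant open set $X\times Y'$ corresponds to pullback along the inclusion. Multiplying $Y$ by another manifold corresponds to pullback along the projection.
* **(K3)** Extension by the identity along an open embedding $X\to X'$ corresponds to pullback along the collapse map $X'^+\to X^+$.
* **(K4)** If $X\times Y$ is parallelized, then $\nu(\kappa(h))$ is, up to sign, the bundle with clutching function $dh_1:X^+\wedge Y_+\to GL$.

For (K1), a homotopy gives a concordance, and appending a smooth isotopy does not change the pulled-back structure. Properties (K2) and (K3) are naturality and excision. For (K4), both tangent bundles are trivialized. Over the region where the structures agree, their identification is $dh_1\oplus1$ for $u\ge1$ and is the identity elsewhere.

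An *$N$-family* is a compactly supported diffeomorphism $\phi$ of $N\times\mathbb R^d$ which preserves the projection to $N$. Applying the Alexander isotopy $u\,\phi_b(x/u)$ in each fibre defines
$$\kappa(\phi)\in E(\Sigma^{d+1}N_+).$$
A smooth family in $\mathrm{Diff}_c(\mathbb R^m)$, compactly supported in a parameter $b\in N\times\mathbb R^k$, will be regarded as an $N$-family with $d=k+m$.

**Lemma 2.1.** *Let $\phi$ be an $N$-family, with $d\ge2$.*

*(a) Take $X=N\times\mathbb R^d$ and $Y=\mathbb R$. Every admissible isotopy $h$ ending at $\phi\times\mathrm{id}_{\mathbb R}$ and preserving the projection to $N$ satisfies $\kappa(h)=\kappa(\phi)$.*

*(b) The class $\kappa(\phi)$ is invariant under compactly supported smooth isotopies of $N$-families. Transplanting $\phi$ by an open embedding $\mathbb R^d\to\mathbb R^d$ changes it at most by sign.*

*(c) Suppose $\kappa(\phi)\neq0$. Transplant $\phi$ by an open embedding $\mathbb R^d\to T^d$, and take its product with the identity of $T^a$. The resulting diffeomorphism of $F=N\times T^{d+a}$ is the end of an admissible isotopy $h$ with $\kappa(h)\ne0$ in $E(S^1\wedge F_+)$.*

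*Proof.* (a) Let $D\subset\mathbb R^d$ be a large closed ball. A homeomorphism of $D\times\mathbb R$ fixing the boundary preserves both ends. It therefore extends to the two-point compactification, which is a closed $(d+1)$-ball. This extension is continuous in compact families.

The group of homeomorphisms of a ball fixing its boundary is contractible, by the Alexander trick. Thus any two isotopies as in (a), viewed as maps from $N\times[0,1]$ to this group, are homotopic with fixed ends. One such isotopy is the product of the Alexander isotopy of $\phi$ with $\mathrm{id}_{\mathbb R}$. Now apply (K1) and (K2).

(b) By (a), any compactly supported topological isotopy over $N$ computes $\kappa(\phi)$. The claims follow from (K1) and (K3), since the collapse map $S^d\to S^d$ has degree $\pm1$.

(c) The collapse map $T^d_+\to S^d$ has a stable right inverse, so it is injective on $E$ after smashing with $S^1\wedge N_+$. The projection forgetting $T^a$ has a section. Apply (K3) and (K2). ∎

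## 3. Two lemmas at the prime 7

**Lemma 3.1.** *For every $j\ge2$ with $j\equiv2\pmod3$, there is a map $P^{4j}\to\mathrm{Top}(12)/O(12)$ whose associated vector bundle is stably nontrivial.*

*Proof.* For $j=2$ this is Milnor's example, and we recall the argument. An element of order 7 in $\pi_7(\mathrm{Top}/O)=\mathbb Z/28$ extends to a map $y:P^8\to\mathrm{Top}/O$. If $\nu(y)=0$, then $y$ lifts to $\mathrm{Top}$, so $\pi_7\mathrm{Top}$ contains an element of order 7. This contradicts the exact sequence
$$\pi_8G\longrightarrow\pi_8(G/\mathrm{Top})=\mathbb Z\longrightarrow\pi_7\mathrm{Top}\longrightarrow\pi_7G=\mathbb Z/240,$$
in which $\pi_8G$ is finite. Here $G$ is the monoid of stable self-equivalences of the sphere. So $\nu(y)\ne0$. By (M), the map $y$ lifts to $\mathrm{Top}(12)/O(12)$.

For every $m\ge8$ there is an Adams map $P^{m+12}\to P^m$ inducing an isomorphism on $K$-theory [Ad, CN]. It also induces an isomorphism on $KO_{(7)}$, which is a natural retract of $K_{(7)}$. Composing the lift of $y$ with these maps gives all the other values of $j$. ∎

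Recall that $J:\pi_{11}SO\to\pi_{11}^s=\mathbb Z/504$ is onto. Call a map $\alpha:S^{23}\to S^{12}$ *7-essential* if the order of its stable class is divisible by 7.

Let $C=S^{12}\cup_\alpha e^{24}$. The lattice $\mathrm{ch}\,\widetilde K(C)\subset\mathbb Q^2$ is spanned by $(1,e)$ and $(0,1)$, where $e$ represents the complex $e$-invariant of $\alpha$. This invariant is injective on the 7-torsion of $\pi_{11}^s$ [Ad]. Thus $e\notin\mathbb Z_{(7)}$ when $\alpha$ is 7-essential.

**Lemma 3.2.** *Let $j\ge5$ with $j\equiv2\pmod 3$, and put $m=4j-12$. Let $\alpha$ be 7-essential. If $z\in E(P^m\wedge S^{12})$ satisfies $\nu(z)\ne0$, then*
$$(1\wedge\alpha)^*z\ne0\quad\text{in }E(P^m\wedge S^{23}).$$

*Proof.* Suppose not. Then $z$ extends over $P^m\wedge C$. Hence $\nu(z)$ extends to a stable vector bundle $\zeta$ on $P^m\wedge C$ which is topologically trivial. From now on, localize all groups at 7.

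Put $D=S^m\wedge C$. Apart from the base point, it has cells of dimensions $4j$ and $4j+12$. There is a cofibre sequence
$$S^{m-1}\wedge C\longrightarrow P^m\wedge C\xrightarrow{\ \pi\ }D\xrightarrow{\ \pm7\ }D .$$
The positive-dimensional cells of the first space have odd dimensions, so its $\widetilde{KO}_{(7)}$ vanishes. Therefore $\zeta=\pi^*\eta$ for some $\eta\in\widetilde{KO}(D)_{(7)}$. Since $\zeta$ is topologically trivial, exactness gives
$$\eta=7\tau\quad\text{in }[D,B\mathrm{Top}]_{(7)}\tag{3.1}$$
for some $\tau$.

The image of $\widetilde K(D)_{(7)}$ under the Chern character is
$$\Lambda=\{(a,b)\in\mathbb Q^2:\ a\in\mathbb Z_{(7)},\ b-ea\in\mathbb Z_{(7)}\}.$$
Write $\mathrm{ch}(\eta\otimes\mathbb C)=(a,b)\in\Lambda$. We will show that 7 divides $a$.

Products in $\widetilde H^*(D;\mathbb Q)$ vanish. So the classes $L_i$ are additive on bundles over $D$, and the expansion of $\log(x/\tanh x)$ gives
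$$L_i(\eta)=2^{2i}(2^{2i-1}-1)\frac{B_{2i}}{2i}\,\mathrm{ch}_{2i}(\eta\otimes\mathbb C).\tag{3.2}$$
Here $B_2=\frac16$, $B_4=-\frac1{30}$, and so on, are the Bernoulli numbers.

Let $\tau'$ be a topological bundle of rank $4r$ over $D$, with Thom class $\Delta$ from (T). Apply the Adams operation $\psi^2$ and write $\psi^2\Delta=2^{2r}\theta\,\Delta$, where $\theta\in K(D)[\frac12]$. Taking Chern characters gives
$$\mathrm{ch}\,\theta=1-\sum_{i\geq 1}(2^{2i}-1)L_i(\tau').$$
Hence
$$\big((2^{2j}-1)L_j(\tau'),\ (2^{2j+6}-1)L_{j+3}(\tau')\big)\in\Lambda .$$
By additivity this also holds for the localized class $\tau$. Together with (3.1) and (3.2), it gives
$$(d_ja,\ d_{j+3}b)\in\Lambda,\tag{3.3}$$
where
$$d_i=u_i\,\frac{2^{2i-1}-1}{7},\qquad u_i=2^{2i}(2^{2i}-1)\frac{B_{2i}}{2i}.$$

Let $i\equiv2\pmod3$. Then 7 divides $2^{2i-1}-1$. Also $2i\equiv4\pmod 6$, so Kummer's congruence shows that $u_i\in\mathbb Z_{(7)}$ and $u_i\equiv u_2=-2\pmod7$. Thus $d_j,d_{j+3}\in\mathbb Z_{(7)}$, and
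$$d_{j+3}-d_j\equiv-2\cdot2^{2j-1}\cdot\frac{2^6-1}{7}\equiv-18\not\equiv0\pmod7 .$$

Both $b-ea$ and, by (3.3), $d_{j+3}b-e\,d_ja$ lie in $\mathbb Z_{(7)}$. Hence $(d_{j+3}-d_j)ea\in\mathbb Z_{(7)}$, and so $ea\in\mathbb Z_{(7)}$. Since $e\notin\mathbb Z_{(7)}$, the number $a$ is divisible by 7.

This means that $\eta|_{S^{4j}}$ is divisible by 7. Its pullback to $P^{4j}=P^m\wedge S^{12}$ is therefore zero. But this pullback is $\nu(z)$, a contradiction. ∎

## 4. Exotic families in standard Euclidean space

Give $\mathbb R^{12}\times S^{11}$ the contact form $p\cdot dq$, and give $\mathbb R^{23}$ its standard contact structure.

**Lemma 4.1.** *For every open ball $U\subset\mathbb R^{12}$ centred at $0$, there is a contact embedding $\iota:U\times S^{11}\to\mathbb R^{23}$ whose Pontryagin–Thom map*
$$\alpha_\iota:S^{23}\longrightarrow(U\times S^{11})^+\longrightarrow U^+\cong S^{12}$$
*is 7-essential.*

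*Proof.* A Legendrian immersion $S^{11}\to\mathbb R^{23}$ determines a complex trivialization of $TS^{11}\otimes\mathbb C$. By Gromov's $h$-principle [EM, §16.1], every homotopy class of such trivializations is realized. A generic Legendrian immersion is an embedding, so every class is realized by an embedding.

By the Legendrian neighbourhood theorem, this embedding extends to a coorientation-preserving contact embedding $\iota$ of a neighbourhood of $\{0\}\times S^{11}$. The dilations $(q,p)\mapsto(cq,p)$, $c>0$, are contactomorphisms. We may therefore assume that $\iota$ is defined on $U\times S^{11}$.

The stable class of $\alpha_\iota$ is the framed bordism class of $S^{11}$ with the stable framing
$$d\iota:TS^{11}\oplus\mathbb R^{12}\longrightarrow\mathbb R^{23}.$$
The contact structure on the source gives a fixed identification $TS^{11}\oplus\mathbb R^{12}\cong(TS^{11}\otimes\mathbb C)\oplus\mathbb R$. Under it, $d\iota$ is homotopic to the chosen complex trivialization plus the identity of $\mathbb R$.

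Change that trivialization by a generator $v$ of $\pi_{11}U(11)=\pi_{11}U$. The framed bordism class changes by $\pm J(v_{\mathbb R})$. The map $\pi_{11}U\to\pi_{11}SO$ is an isomorphism after inverting 2, so this change is nonzero at 7. At least one of the two embeddings is therefore 7-essential. ∎

For the rest of this section, fix $k\ge5$ with $k\equiv5\pmod{12}$.

**Proposition 4.2.** *There is a compactly supported smooth family of contactomorphisms $g_b$ of $\mathbb R^{23}$, with $b\in N\times\mathbb R^k$, such that $\kappa(g)\ne0$.*

*Proof.* Put $Q=N\times\mathbb R^k$ and $4j=k+15$. Then $j\ge5$ and $j\equiv2\pmod3$.

*Step 1: a family of diffeomorphisms.* The manifold $N$ is parallelizable, so its top cell splits off stably. Its 2-skeleton is stably a wedge of spheres and Moore spaces, determined by its homology. Since $H_1(N)=\mathbb Z^2\oplus\mathbb Z/7$, the space $P^2$ is a stable retract of $N_+$. For $k\ge5$ we are in the Freudenthal range, so there are maps
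$$P^{k+2}\xrightarrow{\ i\ }Q^+=\Sigma^kN_+\xrightarrow{\ c\ }P^{k+2},\qquad c\circ i\simeq\mathrm{id}.$$

We have $\Sigma^{13}P^{k+2}=P^{4j}$. By (M), the map of Lemma 3.1 is adjoint to a map $P^{k+2}\to\mathrm{Diff}_c(\mathbb R^{12})$. Compose it with $c$, and represent the result by a compactly supported smooth family $f_b$, $b\in Q$.

The derivative $A_b(q)=df_b(q)$ is a based map $(Q\times\mathbb R^{12})^+\to GL_{12}(\mathbb R)$. By (M) and Lemma 3.1, it has two properties:

* It is null-homotopic as a map to $\mathrm{Top}(12)$.
* The bundle $\xi$ on $S^1\wedge Q^+\wedge S^{12}$ with clutching function $A$ satisfies $i^*\xi\ne0$ in $\widetilde{KO}(P^{4j})=\mathbb Z/7$.

Here and below, $i$ also denotes its suspensions.

*Step 2: the cotangent lift.* Consider the diffeomorphism
$$h_1(b,q,p)=\big(b,\ f_b(q),\ A_b(q)^{-T}p\big)$$
of $Q\times\mathbb R^{12}\times\mathbb R^{12}$. Inverse transpose is the identity on the deformation retract $O(12)$ of $GL_{12}(\mathbb R)$, so $A^{-T}\simeq A$. Hence there is a homotopy $A_{b,u}(q)\in\mathrm{Top}(12)$ from the identity to $A_b(q)^{-T}$, compactly supported in $(b,q)$. Let $f_{b,u}$ be the Alexander isotopy of $f_b$, and put
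$$h_u(b,q,p)=\big(b,\ f_{b,u}(q),\ A_{b,u}(q)(p)\big).$$

For a large ball $U\subset\mathbb R^{12}$, this is an admissible isotopy with $X=Q\times U$ and $Y=\mathbb R^{12}$. Since $Y$ is contractible, its invariant is a class
$$z\in E(S^1\wedge Q^+\wedge S^{12}).$$
The derivative $dh_1$ is block triangular, with diagonal blocks $1$, $A$ and $A^{-T}$. By (K4), $\nu(z)=\pm2\xi$. In particular,
$$\nu(i^*z)\ne0.\tag{4.1}$$

*Step 3: the cosphere bundle.* The isotopy $h$ preserves the set $\{p\ne0\}$. Identify $\mathbb R^{12}\setminus0$ with $S^{11}\times\mathbb R$, using $\rho=\log|p|$. In these coordinates,
$$h_1(b,y,\rho)=\big(b,\ \hat f_b(y),\ \rho+\ell_b(y)\big),\qquad y\in U\times S^{11}.$$
Here $\hat f_b$ is the contact lift of $f_b$, and $\ell$ is smooth and compactly supported in $(b,y)$.

Append the smooth isotopy which scales $\ell$ to zero. We obtain an admissible isotopy ending at $\hat f\times\mathrm{id}_{\mathbb R}$, now with $X=Q\times U\times S^{11}$ and $Y=\mathbb R$. By (K1) and (K2), its invariant is the pullback of $z$ under the projection $(U\times S^{11})^+\to U^+$.

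*Step 4: transplanting.* Choose $\iota$ as in Lemma 4.1. Let $g_b=\iota\hat f_b\iota^{-1}$, extended by the identity to $\mathbb R^{23}$. These maps are compactly supported contactomorphisms.

Transplant the isotopy of Step 3 by $\mathrm{id}_Q\times\iota\times\mathrm{id}_{\mathbb R}$. The result ends at $g\times\mathrm{id}_{\mathbb R}$ and preserves the projection to $N$. By (K3) and Lemma 2.1(a),
$$\kappa(g)=(1\wedge\alpha_\iota)^*z .$$
Consequently $i^*\kappa(g)=(1\wedge\alpha_\iota)^*i^*z$. This is nonzero by (4.1) and Lemma 3.2, applied with $m=k+3=4j-12$. ∎

**Proposition 4.3.** *There is a compactly supported smooth family $\phi_b\in\mathrm{Symp}_c(\mathbb R^{24})$, with $b\in N\times\mathbb R^{k-1}$, such that $\kappa(\phi)\ne0$.*

*Proof.* Write the family of Proposition 4.2 as $g_{b,t}$, with $b\in N\times\mathbb R^{k-1}$ and $t\in\mathbb R$. We may assume that it is supported in $0<t<1$. Let $\lambda=dx_0+\sum_{i=1}^{11} y_i\,dx_i$ be the standard contact form, and write $g_{b,t}^*\lambda=e^{\ell_{b,t}}\lambda$. For $0\le u\le1$, define loops of diffeomorphisms of $\mathbb R^{23}\times\mathbb R$ by
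$$G^u_{b,t}(w,\rho)=\big(g_{b,t}(w),\ \rho-u\,\ell_{b,t}(w)\big),\qquad 0\le t\le1 .$$
Let $W^u_{b,t}$ be their generating vector fields. These are invariant under translation in $\rho$.

Call a smooth family of fields $V_{b,t}$ a *cut-off* of $W^u$ if it is compactly supported in $(b,w)$, vanishes for $\rho\le0$, and equals $W^u$ for $\rho\ge1$. A cut-off is bounded, so its flow exists. Its time-one map is the identity for $\rho\le0$. It is also the identity for $\rho\gg0$, because $G^u_{b,1}=\mathrm{id}$. So the time-one map is an $N$-family.

Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to 0 for $\rho\le0$ and to 1 for $\rho\ge1$. The cut-offs of a given $W^u$ form a convex set, and the fields $\chi W^u$ connect different values of $u$. By Lemma 2.1(b), all these time-one maps have the same invariant $\kappa$. We now consider two particular cut-offs.

For $u=0$, the isotopy $(w,\rho)\mapsto(g_{b,\chi(\rho)t}(w),\rho)$ is generated by a cut-off. Its time-one map is $(g_{b,\chi(\rho)}(w),\rho)$. Linear interpolation from $\chi(\rho)$ to $\rho$ is a compactly supported isotopy from this map to $(g_{b,\rho}(w),\rho)$. The latter is the $N$-family $g$ with its coordinates reordered. The common invariant is therefore $\pm\kappa(g)\ne0$.

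For $u=1$, the maps $G^1_{b,t}$ preserve $e^\rho\lambda$. They are generated, with respect to $d(e^\rho\lambda)$, by Hamiltonians $e^\rho K_{b,t}(w)$ with $K$ compactly supported. The Hamiltonian field of $\chi(\rho)e^\rho K_{b,t}(w)$ is a cut-off. Its time-one maps $\phi_b$ are compactly supported symplectomorphisms of $(\mathbb R^{23}\times\mathbb R,d(e^\rho\lambda))$.

Finally, the coordinates $(x_0,x_i;\,e^\rho,e^\rho y_i)$ identify this symplectic manifold with an open half-space in standard $\mathbb R^{24}$. Extend $\phi_b$ by the identity and apply Lemma 2.1(b). ∎

## 5. From families to symplectomorphisms

Write $\omega_0$ for the standard form on $\mathbb R^{24}$. The next lemma is a version of the usual weak coupling argument.

**Lemma 5.1.** *Let $(B,\omega_B)$ be symplectic. Let $\Phi(b,x)=(b,\phi_b(x))$ be a compactly supported diffeomorphism of $B\times\mathbb R^{24}$, with every $\phi_b$ symplectic. Then there is a smooth path of diffeomorphisms $\Phi_\delta$, $0\le\delta\le\delta_0$, supported in a fixed compact set, such that $\Phi_0=\Phi$ and, for $\delta>0$, the map $\Phi_\delta$ preserves*
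$$\Omega_\delta=\delta^{-1}\omega_B+\omega_0 .$$
*The same holds with additional compactly supported parameters.*

*Proof.* Let $\lambda_0$ be a primitive of $\omega_0$. The form $\Phi^*\lambda_0-\lambda_0$ is compactly supported and closed on each fibre $\mathbb R^{24}$. On each fibre it has a unique compactly supported primitive. Thus
$$\Phi^*\lambda_0-\lambda_0=dS+\beta,$$
where $S$ and $\beta$ are compactly supported and $\beta$ vanishes on vertical vectors. It follows that $\Phi^*\Omega_\delta=\Omega_\delta+d\beta$.

Consider Moser's equation $\iota_V(\Omega_\delta+u\,d\beta)=-\beta$ for $0\le u\le1$. Use superscripts $h$ and $v$ for components along $B$ and $\mathbb R^{24}$. The form $d\beta$ vanishes on pairs of vertical vectors. After multiplying the horizontal part by $\delta$, the equation becomes
$$\iota_{V^h}\omega_B+\delta u\,(\iota_Vd\beta)^h=-\delta\beta,\qquad
\iota_{V^v}\omega_0+u\,(\iota_{V^h}d\beta)^v=0 .$$

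This linear system is smooth at $\delta=0$. There it is block triangular and invertible, and its solution is $V=0$. By compactness of the support of $\beta$, it has a unique smooth solution $V_{\delta,u}$ for $0\le\delta\le\delta_0$. This solution is supported in $\operatorname{supp}\beta$.

Let $\mu_\delta$ be its flow from $u=0$ to $u=1$. Then $\mu_0=\mathrm{id}$, and $\mu_\delta^*(\Omega_\delta+d\beta)=\Omega_\delta$ for $\delta>0$. Put $\Phi_\delta=\Phi\circ\mu_\delta$. The construction is smooth in parameters, and gives the identity when $\Phi$ is the identity. ∎

**Proof of Theorem C.** Write $n=12+l$ and put $k=q+2l+1$. Then $k\equiv5\pmod{12}$. Proposition 4.3 gives a family over $N\times\mathbb R^q\times\mathbb R^{2l}$. Apply Lemma 5.1 with $B=\mathbb R^{2l}$ and with parameters in $N\times\mathbb R^q$.

For fixed $\delta>0$, the form $\Omega_\delta$ is linearly equivalent to the standard form on $\mathbb R^{2n}$. We obtain a based map $\Sigma^qN_+\to\mathrm{Symp}_c(\mathbb R^{2n})$. By Lemma 2.1(b), its $N$-family has $\kappa\ne0$. A null-homotopy in $\mathrm{Diff}_c(\mathbb R^{2n})$ could be smoothed to a compactly supported isotopy of $N$-families, which would force $\kappa=0$.

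The cells of $\Sigma^qN_+$ other than the base point have dimensions between $q$ and $q+3$. So at least one of the groups $\pi_q,\dots,\pi_{q+3}$ of $\mathrm{Symp}_c(\mathbb R^{2n})$ is nonzero. This holds for infinitely many $q$. ∎

We use the convention $\iota_{X_H}\omega=dH$.

**Definition.** A *Hamiltonian contraction* of a symplectomorphism $\psi$ of a closed manifold is a smooth path of symplectomorphisms $(\psi_\varepsilon)_{0<\varepsilon\le1}$ such that:

* $\psi_1=\psi$, and $\psi_\varepsilon\to\mathrm{id}$ uniformly as $\varepsilon\to0$;
* $\partial_\varepsilon\psi_\varepsilon=X_{H_\varepsilon}\circ\psi_\varepsilon$ for a smooth, uniformly bounded family of functions $H_\varepsilon$.

We put $\psi_0=\mathrm{id}$ and normalize each $H_\varepsilon$ to have mean zero.

**Lemma 5.2.** *For a Hamiltonian contraction, $t\mapsto\psi_{t^2}$ is a continuous Hamiltonian flow.*

*Proof.* Let $e_i(t)=\frac1i+(1-\frac1i)t^2$. The smooth Hamiltonian flows $\psi_{e_i(t)}\psi_{1/i}^{-1}$ converge uniformly to $\psi_{t^2}$. Their Hamiltonians are $e_i'(t)H_{e_i(t)}$. These converge uniformly for $t\ge t_0>0$, and are bounded by $2t\sup|H|$. Hence they converge uniformly for $0\le t\le1$. ∎

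**Proposition 5.3.** *For $n\ge16$, the manifold $F=X_n$ has a symplectomorphism $\psi$ with the following properties.*

*(a) It admits a Hamiltonian contraction.*

*(b) It is the end of an admissible isotopy $h$ with $\kappa(h)\ne0$ in $E(S^1\wedge F_+)$.*

*Proof.* Write $F=B\times T^{24}$, where $B=X_{n-12}=N\times T^{2n-27}$. Take the family over $N\times\mathbb R^4$ given by Proposition 4.3 with $k=5$. Extend it by the identity to $N\times T^4$ and pull it back to $B$. Apply Lemma 5.1, and choose $R$ so that all $\Phi_\delta$ are supported in $\{|x|\le R\}$.

Let $m_\varepsilon(b,x)=(b,\varepsilon x)$. Since $m_\varepsilon^*(\omega_B+\omega_0)=\varepsilon^2\Omega_{\varepsilon^2}$, the maps
$$\psi_\varepsilon=m_\varepsilon\Phi_{\varepsilon^2}m_\varepsilon^{-1}$$
preserve $\omega_B+\omega_0$. They are supported in $\{|x|\le R\varepsilon\}$. For $0<\varepsilon\le\varepsilon_0$, with $\varepsilon_0$ small, we regard them as symplectomorphisms of $B\times T^{24}$. Put $\psi=\psi_{\varepsilon_0}$.

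(a) Write $\Phi_\delta=(\Phi_\delta',\Phi_\delta'')$ and $y=x/\varepsilon$. Then
$$\psi_\varepsilon(b,x)=\big(\Phi'_{\varepsilon^2}(b,y),\ \varepsilon\,\Phi''_{\varepsilon^2}(b,y)\big).$$
Since $\Phi'_0(b,y)=b$, we have $\psi_\varepsilon\to\mathrm{id}$ uniformly, and $D_y\Phi'_\delta=O(\delta)$. On the support $|y|\le R$, the two components of $\partial_\varepsilon\psi_\varepsilon$ are
$$2\varepsilon\,\partial_\delta\Phi'-\varepsilon^{-1}(D_y\Phi')y=O(\varepsilon),\qquad
\Phi''+2\varepsilon^2\partial_\delta\Phi''-(D_y\Phi'')y=O(1).$$
Thus the generating symplectic vector field is uniformly bounded.

Since $H^1_c(B\times\mathbb R^{24};\mathbb R)=0$, this field has a unique compactly supported Hamiltonian $H_\varepsilon$. It vanishes for $|x|\ge R\varepsilon$, so it extends to $F$. Integration along rays in $\mathbb R^{24}$ shows that it is smooth in $\varepsilon$ and that $|H_\varepsilon|=O(\varepsilon)$. Rescaling $(0,\varepsilon_0]$ to $(0,1]$ gives a Hamiltonian contraction.

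(b) The path $m_{\varepsilon_0}\Phi_\delta m_{\varepsilon_0}^{-1}$, $0\le\delta\le\varepsilon_0^2$, is a smooth isotopy from $m_{\varepsilon_0}\Phi m_{\varepsilon_0}^{-1}$ to $\psi$. Its initial map is of the form considered in Lemma 2.1(c), with $d=28$. Apply that lemma and (K1). ∎

## 6. The symplectic mapping torus

For a symplectomorphism $\psi$ of a closed connected manifold $(F,\omega)$, put
$$\widehat F=F\times\mathbb R\times S^1,\qquad\Omega=\omega+ds\wedge d\theta,\qquad D_\psi(x,s,\theta)=(\psi^{-1}x,s+1,\theta).$$
The quotient $M_\psi=\widehat F/\langle D_\psi\rangle$ is a closed symplectic manifold. Translation in $s$ defines a symplectic flow $T_t$ on it, and
$$T_1[x,s,\theta]=[\psi(x),s,\theta].$$

### 6.1. The time-one map lies in Hameo

**Proposition 6.1.** *If $\psi$ admits a Hamiltonian contraction, then so does $T_1$. Moreover, $M_\psi$ is symplectically homeomorphic to $F\times T^2$.*

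*Proof.* Let $\psi_\varepsilon$ and $H_\varepsilon$ be the contraction and its Hamiltonians. We first construct symplectomorphisms $M_{\psi_\varepsilon}\to M_\psi$ whose lifts converge as $\varepsilon\to0$.

Choose a smooth $\zeta:[0,1]\to[0,1]$ equal to 0 near 0 and to 1 near 1. Put $e(s,\varepsilon)=1-\zeta(s)(1-\varepsilon)$. For $0\le\varepsilon\le1$ define
$$a_{s,\varepsilon}=\psi^{-1}\psi_{e(s,\varepsilon)}\qquad(0\le s\le1),$$
and extend to $s\in\mathbb R$ by
$$a_{s+1,\varepsilon}=\psi^{-1}a_{s,\varepsilon}\psi_\varepsilon.\tag{6.1}$$
This is a continuous family of homeomorphisms of $F$. For $\varepsilon>0$ it is smooth, and its generating fields in both parameters are Hamiltonian.

Let $A_{s,\varepsilon}$ and $K_{s,\varepsilon}$ be the mean-zero Hamiltonians in the directions $s$ and $\varepsilon$ respectively. For $0\le s\le1$ they are
$$A_{s,\varepsilon}=-(1-\varepsilon)\zeta'(s)\,H_{e(s,\varepsilon)}\circ\psi,\qquad K_{s,\varepsilon}=\zeta(s)\,H_{e(s,\varepsilon)}\circ\psi.\tag{6.2}$$
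Also $A_{s+1,\varepsilon}=A_{s,\varepsilon}\circ\psi$. The function $A$ extends continuously to $\varepsilon=0$. Indeed $H$ is bounded, and $e(s,\varepsilon)=0$ forces $\zeta(s)=1$ and hence $\zeta'(s)=0$.

Define homeomorphisms of $\widehat F$ by
$$\Theta_\varepsilon(x,s,\theta)=\big(a_{s,\varepsilon}(x),\ s,\ \theta-A_{s,\varepsilon}(a_{s,\varepsilon}(x))\big).$$
They and their inverses depend continuously on $\varepsilon\in[0,1]$, and $\Theta_1=\mathrm{id}$. By (6.1),
$$\Theta_\varepsilon D_{\psi_\varepsilon}=D_\psi\Theta_\varepsilon .$$
For $\varepsilon>0$, the map $(x,s)\mapsto a_{s,\varepsilon}(x)$ pulls $\omega$ back to $\omega+ds\wedge d(A\circ a)$. Therefore $\Theta_\varepsilon$ preserves $\Omega$. It follows that $\Theta_0$ descends to a symplectic homeomorphism $F\times T^2\to M_\psi$.

Next we check that $K$, viewed as a function on $\widehat F$, generates the path $\varepsilon\mapsto\Theta_\varepsilon$. The generating field is $X_{K_{s,\varepsilon}}+c\,\partial_\theta$, where
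$$c=-\big(\partial_\varepsilon(A\circ a)\big)\circ a^{-1}.$$
For each $s$, the function $c$ has mean zero on $F$. The field is symplectic, so $d_FK-c\,ds$ is closed. Hence $c+\partial_sK$ is constant along $F$. It has mean zero, so it vanishes. Thus $d_FK-c\,ds=dK$, as required.

Now put
$$\Psi_\varepsilon=\Theta_\varepsilon\circ(\psi_\varepsilon\times\mathrm{id})\circ\Theta_\varepsilon^{-1}.$$
These maps commute with $D_\psi$, so they descend to $M_\psi$. There $\Psi_1=T_1$, and $\Psi_\varepsilon\to\mathrm{id}$ uniformly as $\varepsilon\to0$. On $\widehat F$, the path is generated by
$$\mathcal H_\varepsilon=K+H_\varepsilon\circ\mathrm{pr}_F\circ\Theta_\varepsilon^{-1}-K\circ\Psi_\varepsilon^{-1}.$$

Each term is independent of $\theta$ and has mean zero on $F$ for every $s$. The function $\mathcal H_\varepsilon\circ D_\psi-\mathcal H_\varepsilon$ is constant, because the path commutes with $D_\psi$. By the normalization it is zero. So $\mathcal H_\varepsilon$ descends to $M_\psi$. All the maps in its formula preserve $s$, and (6.2) therefore gives $|\mathcal H_\varepsilon|\le3\sup|H|$. Thus $\Psi_\varepsilon$ is a Hamiltonian contraction of $T_1$. ∎

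### 6.2. The time-one map is not Hamiltonian

**Proposition 6.2.** *Let $F=X_n$, and let $\psi$ be a symplectomorphism satisfying Proposition 5.3(b). Then $M_\psi$ is not diffeomorphic to $F\times T^2$, and $T_1\notin\mathrm{Ham}(M_\psi)$.*

*Proof.* Put $M_0=F\times T^2$. Let $h_u$ be the given isotopy from the identity to $\psi$. Define a homeomorphism
$$\bar h:M_0\to M_\psi,\qquad \bar h(x,s,\theta)=[\psi^{-1}h_{1-s}(x),s,\theta]\quad(0\le s\le1).$$
By the definition of $\kappa$, the class $\sigma(\bar h)$ is the pullback of $-\kappa(h)$ along
$$(M_0)_+\longrightarrow(F\times S^1_s)_+\longrightarrow S^1\wedge F_+ .$$
Let $\sigma_0\in E((F\times S^1_s)_+)$ be the intermediate class. It vanishes on $F\times\{0\}$. It is nonzero: since $F\times\{0\}$ is a retract of $F\times S^1$, the second map is injective on $E$. Hence $\sigma(\bar h)\ne0$ as well.

*The manifolds are not diffeomorphic.* By Mal'cev's theorem, every automorphism of the fundamental group of a nilmanifold is induced by a diffeomorphism. Nilmanifolds are aspherical. So if there were a diffeomorphism $M_0\to M_\psi$, there would be one homotopic to $\bar h$. Then (R) would give $\sigma(\bar h)=0$, a contradiction.

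*The map $T_1$ is not Hamiltonian.* Suppose it is. Follow the path $T_t$, $0\le t\le1$, by a Hamiltonian isotopy back to the identity. After reparametrization this is a smooth loop $(\gamma_t)_{t\in S^1}$ of symplectomorphisms of $M_\psi$.

The integral of the closed form $ds$ along an orbit of this loop does not depend on the orbit. We compute it by averaging over $M_\psi$. The path $T_t$ contributes 1. The Hamiltonian part contributes 0, because for every function $H$,
$$\int_{M_\psi}ds(X_H)\,\Omega^{n+1}=(n+1)\int_{M_\psi}ds\wedge dH\wedge\Omega^n=0 .$$
Thus the orbits wind once around the $s$-circle.

The orbit class of a loop of diffeomorphisms is central in the fundamental group. Transport this class to $M_0$ using $\bar h$. The centre of $\pi_1(M_0)$ is generated by the circle fibre of $N$ and the torus factors. So the class is the orbit class of a smooth circle action of the form
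$$R_t(x,s,\theta)=(R'_t(x),\ s+t,\ \theta+bt),$$
where $b\in\mathbb Z$ and $R'_t$ is a circle action on $F$.

Define diffeomorphisms $\bar\gamma(m,t)=(\gamma_t(m),t)$ of $M_\psi\times S^1$ and $\bar R(m,t)=(R_t(m),t)$ of $M_0\times S^1$. The two homeomorphisms
$$\bar\gamma\circ(\bar h\times\mathrm{id}),\qquad(\bar h\times\mathrm{id})\circ\bar R$$
from $M_0\times S^1$ to $M_\psi\times S^1$ induce the same map on fundamental groups. They are therefore homotopic. By (R) and the naturality in (S),
$$\mathrm{pr}^*\sigma(\bar h)=\bar R^*\mathrm{pr}^*\sigma(\bar h),$$
where $\mathrm{pr}:M_0\times S^1\to M_0$ is the projection.

Pull this equality back along the map $F\times S^1\to M_0\times S^1$ given by $(x,t)\mapsto(x,0,0,t)$. The left side becomes zero, since $\sigma_0$ vanishes on $F\times\{0\}$. The right side becomes the pullback of $\sigma_0$ by the diffeomorphism $(x,t)\mapsto(R'_t(x),t)$, which is nonzero. This contradiction proves the proposition. ∎

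### 6.3. Proofs of Theorems A and B

**Proof of Theorem A.** Let $n\ge17$. Take $\psi$ on $F=X_{n-1}$ from Proposition 5.3, and put $M=M_\psi$. By Proposition 6.1 and Lemma 5.2, $T_1\in\mathrm{Hameo}(M)$. In particular, $T_1\in\mathrm{Symp}_0(M)$ is a uniform limit of Hamiltonian diffeomorphisms. By Proposition 6.2 it is not Hamiltonian. The same two propositions show that $M$ is symplectically homeomorphic, but not diffeomorphic, to $F\times T^2=X_n$. ∎

**Proof of Theorem B.** Take $\psi$ and its contraction from Proposition 5.3, and put $\lambda_t=\psi_{t^2}$. By Lemma 5.2 this is a continuous Hamiltonian flow, and each of its maps is a smooth symplectomorphism. For $t>0$, the map $\lambda_t$ is smoothly isotopic to $\psi$. If $\psi$ were smoothly isotopic to the identity, then $M_\psi$ would be diffeomorphic to $X_n\times T^2$, contrary to Proposition 6.2. Thus $\psi$ is a uniform limit of Hamiltonian diffeomorphisms which lies outside $\mathrm{Symp}_0(X_n)$. ∎
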